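\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Mb}[1]{\overline{M_{0,#1}}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hZ}{\widehat{Z}}

\title{Birational uniformization of real algebraic varieties by cactus groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

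\begin{document}

\begin{abstract}
The cactus group $J_n$ is the $S_n$-equivariant fundamental group of the real moduli space $\Mb{n+1}(\R)$. It arises from a finite group by repeatedly blowing up real projective space.

We show that every real variety can be blown up in such a way. Each smooth projective real variety $X$ of dimension $d$ has a smooth birational model $X'\to X$ such that every component of $X'(\R)$ is a finite orbifold cover of $\Mb{d+3}(\R)/S_{d+2}$. In particular, these components are aspherical, and their fundamental groups have finite index in $J_{d+2}$. The statement fails for the weighted cactus groups of Levinson and Liu, and in odd dimensions $d\ge 3$ it fails for the pure cactus group.

The proof first modifies $X$ until its real tangent bundle is stably a twisted permutation bundle. The real locus can then be made transverse to a periodic flow, which gives a versal family of weighted points on the line. Stable reduction of this family yields $X'$.
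\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The real points of the moduli space $\Mb{n+1}$ of stable rational curves form a closed connected manifold of dimension $n-2$. Davis, Januszkiewicz and Scott \cite{DJS98} proved that it is aspherical. Its fundamental group is the \textbf{pure cactus group} $PJ_n$, and its equivariant fundamental group for the action of $S_n$ on the first $n$ markings is the \textbf{cactus group} $J_n$ \cite{Dev99,DJS03,HK06}. The group $J_n$ has one generator $s_{p,q}$ for each interval $[p,q]\subseteq[1,n]$ with $p<q$. The generators are involutions, those of disjoint intervals commute, and conjugation by $s_{p,q}$ reflects the subintervals of $[p,q]$.

Kapranov \cite{Kap93} constructed $\Mb{n+1}$ as an iterated blowup of $\Pj^{n-2}$. The intermediate stages are Hassett's spaces \cite{Has03} of weighted stable curves $\Mb{\mcA(a)}$, where $\mcA(a)=(\frac1a,\ldots,\frac1a,1)$ and $a\le n-1$. Levinson and Liu \cite{LL25} found presentations of the \textbf{weighted cactus groups} $J_n^a=\pi_1^{S_n}(\Mb{\mcA(a)}(\R))$, which form a tower
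\begin{equation}\label{eqn:tower}
J_n=J_n^2\twoheadrightarrow J_n^3\twoheadrightarrow\cdots\twoheadrightarrow J_n^{n-1}.
\end{equation}
For $n\ge4$ the last group is finite. Read from right to left, the tower shows how blowups turn $\R\Pj^{n-2}$ into an aspherical manifold governed by the cactus group. This has no counterpart for complex points, whose fundamental group is a birational invariant of smooth projective varieties.

One may ask how much of this picture depends on starting from projective space. In this paper we show that the outcome depends only on the dimension. The cactus group governs suitable blowups of every smooth projective real variety.

\subsection{Statement of Results}

A \emph{modification} of a smooth projective real variety $X$ is a birational morphism $X'\to X$, defined over $\R$, with $X'$ smooth and projective.

\begin{defn}
Let a finite group $S$ act on a closed connected manifold $B$, so that $J=\pi_1^S(B)$ acts on the universal cover $\widetilde B$. A closed manifold is \emph{uniformized by $J$} if each of its components is diffeomorphic to $\Gamma\backslash\widetilde B$, for some finite-index subgroup $\Gamma\subseteq J$ acting freely. For $J_n$, $PJ_n$ and $J_n^a$, we take $B$ to be the corresponding real moduli space.
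\end{defn}

\begin{thm}\label{thm:main}
Every smooth projective real variety $X$ of dimension $d\ge1$ has a modification $X'\to X$ such that $X'(\R)$ is uniformized by the cactus group $J_{d+2}$. In particular, each component of $X'(\R)$ is aspherical, and its fundamental group is a subgroup of finite index in $J_{d+2}$.
\end{thm}

The theorem applies to every modification of $X$, so these models are cofinal among all birational models. In a given dimension, any two of the resulting connected manifolds have a common finite cover, whichever varieties they came from. Their fundamental groups inherit properties of $J_{d+2}$; for example, they are virtually compact special and linear over $\Z$, by \cite{Gen22}.

The uniformizing map is algebraic, and it exists for a whole family of Hassett spaces. Fix a rational number $0<b\le1$ and put
\[
\mcB=(\underbrace{b,\ldots,b}_{d+1},1,1),\qquad k=\lceil d/2\rceil,\qquad
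T=\langle(1\ 2),(3\ 4),\ldots,(2k-1\ \ 2k)\rangle\subseteq S_{d+1}.
\]
The space $\Mb{\mcB}$ is $\Mb{d+3}$ when $b=1$, and is the Losev--Manin space \cite{LM00} when $b$ is small.

\begin{thm}\label{thm:etale}
Let $X$ be a smooth projective real variety of dimension $d\ge1$.
\begin{enumerate}
\item There are a modification $X'\to X$, a Zariski open set $Z\subseteq X'$ containing $X'(\R)$, a $T$-torsor $Z_1\to Z$ whose fibers over real points consist of real points, and a $T$-equivariant \'etale morphism $Z_1\to\Mb{\mcB}$.
\item If $X(\R)$ is stably parallelizable, there are a modification $X'\to X$ and a morphism $X'\to\Mb{\mcB}$ that is \'etale at every real point. Thus $X'(\R)$ is a finite covering space of $\Mb{\mcB}(\R)$.
\end{enumerate}
\end{thm}

This may be compared with Belyi's theorem \cite{Bel79}, by which every curve over $\overline{\mathbb Q}$ is birational to a finite unramified cover of $M_{0,4}$. Here the dimension is arbitrary and the moduli space is compact, while ramification is excluded only at real points.

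There is also a consequence for Steenrod's problem on the realization of cycles.

\begin{cor}\label{cor:steenrod}
For any topological space $A$ and any $d\ge1$, every class in $H_d(A;\Z/2)$ is the image of the fundamental class of a closed manifold uniformized by $J_{d+2}$.
\end{cor}

Our last result shows that in Theorem~\ref{thm:main} one can neither move down the tower \eqref{eqn:tower} nor pass to the pure subgroup.

\begin{thm}\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item Let $3\le a\le d+1$. No modification of $(\Pj^1)^d$ has real locus uniformized by $J^a_{d+2}$.
\item Let $d\ge3$ be odd, and let $X(\R)$ be a connected nonorientable $d$-manifold of negative sectional curvature. No modification of $X$ has real locus uniformized by $PJ_{d+2}$. Such varieties $X$ exist for every odd $d\ge 3$.
\end{enumerate}
\end{thm}

Orientable $3$-manifolds are parallelizable. So if $X$ is a threefold with connected hyperbolic real locus, then some modification has real locus uniformized by $PJ_5$ if and only if $X(\R)$ is orientable.

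We now describe the closest earlier work. The idea that real blowups produce aspherical manifolds goes back to Gromov's M\"obius band hyperbolization \cite{Gro87}, and was developed for hyperplane arrangements in \cite{DJS98}. The groups obtained there depend on a chosen cubulation or arrangement. Gaifullin \cite{Gai13,Gai16} found, in each dimension, fixed manifolds tiled by permutahedra or associahedra whose finite covers map with nonzero degree onto every closed oriented manifold. His construction does not control the degree, so it realizes only a multiple of an integral homology class. Theorem~\ref{thm:main} and Corollary~\ref{cor:steenrod} are birational and mod $2$ counterparts of his theorem, with no multiplicity. In dimension three, Hilden, Lozano, Montesinos and Whitten \cite{HLMW87} obtained all closed oriented manifolds from finite-index subgroups of one group, by allowing actions with fixed points. Finally, Mikhalkin \cite{Mik97} showed that any two closed connected manifolds of equal dimension are related by smooth blowups and blowdowns. We use no blowdowns, and we keep the given algebraic structure.

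Section~\ref{sec:background} fixes notation. The proof of Theorem~\ref{thm:etale} then has three steps. In Section~\ref{sec:tangent} we modify $X$ until its real tangent bundle is stably a sum of few enough line bundles to come from a twisted permutation representation of $T$. In Section~\ref{sec:flow} we make the real locus, up to this twisting, a cross-section to the scaling flow on $(\R\Pj^1)^{d+1}$. Such a cross-section is a versal family of marked points that are allowed to collide, and in Section~\ref{sec:reduction} we take its stable reduction. Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}.

\section{Setup and Background}\label{sec:background}

\subsection{Real varieties and modifications}

Our projective varieties are geometrically irreducible. We assume that they have real points, since otherwise there is nothing to prove. Torsors and manifolds may be disconnected. An algebraic vector bundle on $X$ gives a topological real vector bundle on $X(\R)$, which we denote by the same letter. The square of a line bundle is trivial on $X(\R)$.

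\begin{lem}\label{lem:degree}
A modification $\mu:X'\to X$ induces a bijection between the components of $X'(\R)$ and those of $X(\R)$, and has degree $1$ mod $2$ on each component.
\end{lem}

\begin{proof}
The map $\mu$ is an isomorphism over the complement of a closed subset $C\subseteq X$ of codimension at least two. Removing $C(\R)$ does not disconnect any component of $X(\R)$, and the real locus of $\mu^{-1}(C)$ is nowhere dense in $X'(\R)$. So the preimage of each component is connected. A point outside $C(\R)$ is a regular value with one preimage.
\end{proof}

By the Nash--Tognoli theorem \cite[Chapter 14]{BCR98} and resolution of singularities \cite{Hir64}, every closed connected smooth manifold is diffeomorphic to the real locus of a smooth projective variety.

\subsection{Hassett spaces with two heavy points}\label{subsec:hassett}

Let $Y=\Mb{\mcB}$. This is a smooth projective variety of dimension $d$, with connected real locus, on which $S_{d+1}$ acts. It contains $Y^\circ=M_{0,d+3}$ as a dense open set. We put the last two markings at $0$ and $\infty$. A point of $Y^\circ$ is then a tuple $(x_1,\ldots,x_{d+1})$ of distinct points of $\mathbb G_m$, up to common scaling.

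For $i\ne c$, the ratio $x_i/x_c$ extends to a morphism $Y\to\Mb{(b,b,1,1)}\cong\Pj^1$, namely the morphism that forgets the other markings \cite[Theorem 4.3]{Has03}. For each $c\in\{1,\ldots,d+1\}$ we obtain a birational morphism
\begin{equation}\label{eqn:rho}
\rho_c=(x_i/x_c)_{i\ne c}:Y\longrightarrow(\Pj^1)^d .
\end{equation}
It maps $Y^\circ$ isomorphically onto the set of tuples of distinct points of $\Pj^1\setminus\{0,1,\infty\}$.

\subsection{Equivariant fundamental groups}

Let a finite group $S$ act on a closed connected manifold $B$. We view $\pi_1^S(B)$ as the group of pairs $(g,\tilde g)$, where $g\in S$ and $\tilde g$ is a lift of $g$ to $\widetilde B$; see \cite[Section 2.3]{LL25}. It is an extension of $S$ by $\pi_1(B)$.

\begin{lem}\label{lem:cover}
Let a subgroup $T\subseteq S$ act freely on a closed manifold $N$, and let $N\to B$ be a $T$-equivariant local diffeomorphism. Then $N/T$ is uniformized by $\pi_1^S(B)$.
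\end{lem}

\begin{proof}
Let $C$ be a component of $N$, with stabilizer $T_C$. By compactness $C\to B$ is a finite covering, so there is a covering $q:\widetilde B\to C$ over $B$. Let $\Gamma$ consist of the pairs $(g,\tilde g)$ with $g\in T_C$ and $q\circ\tilde g=g\circ q$. This subgroup is an extension of $T_C$ by $\pi_1(C)$, so it has finite index in $\pi_1^S(B)$. It acts freely because $T_C$ acts freely on $C$, and $\Gamma\backslash\widetilde B=C/T_C$.
\end{proof}

\section{Simplifying the Tangent Bundle}\label{sec:tangent}

The goal of this section is the following statement. Recall that $k=\lceil d/2\rceil$.

\begin{prop}\label{prop:tangent}
Every smooth projective real variety $X$ of dimension $d$ has a modification $X'$ carrying algebraic line bundles $\mcL,\mcH_1,\ldots,\mcH_k$ such that, as topological bundles on $X'(\R)$,
\begin{equation}\label{eqn:splitting}
TX'(\R)\oplus\R\;\cong\;\mcH_1\oplus\cdots\oplus\mcH_k\oplus\mcL^{\oplus(d+1-k)}.
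\end{equation}
\end{prop}

The use of modifications to split a vector bundle is classical \cite{Kle69}. There are two further difficulties here. The tangent bundle itself changes under each modification, and the number of line bundles must satisfy $2k\le d+1$, since each $\mcH_j$ will use up two marked points.

\subsection{Determinantal modifications}

Call a class in $KO(X(\R))$ \emph{algebraic} if it is a difference of two algebraic vector bundles on $X$. These classes form a subring, which contains the class $\tau_X$ of the tangent bundle. We omit pullbacks along modifications from the notation.

\begin{lem}\label{lem:determinantal}
Let $\epsilon\in KO(X(\R))$ be an algebraic class of rank zero. There are a modification $X'\to X$ and an algebraic line bundle $\mcH$ on $X'$ such that
\[
\tau_{X'}=\tau_X+(1-\epsilon)\mcH-1 .
\]
\end{lem}

\begin{proof}
Write $1-\epsilon=\mcE-\mcF$ for algebraic bundles of ranks $r+1$ and $r\ge1$. Twisting $\mcF$ by a large even power of an ample line bundle does not change its class. So we may assume that $\mcE^\vee\otimes\mcF$ is globally generated.

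Let $P\to X$ be the bundle of lines in $\mcE$, and let $\mcH=\mathcal O_P(1)$. Each homomorphism $\varphi:\mcE\to\mcF$ restricts to the tautological line and gives a section of $\mcF\otimes\mcH$. These sections generate $\mcF\otimes\mcH$. By Bertini's theorem, a general one is transverse to the zero section, and we can choose it to be real because the real homomorphisms are Zariski dense. Its zero locus
\[
X'=\{(x,\ell):\ell\subseteq\ker\varphi_x\}
\]
is smooth of pure dimension $d$. Every geometric fiber of $X'\to X$ is a nonempty projective space. Hence $X'$ is geometrically connected, and the general fiber is a single reduced point. So $X'\to X$ is a modification.

The relative Euler sequence gives $\tau_P=\tau_X+\mcE\mcH-1$, and the normal bundle of $X'$ in $P$ is $\mcF\otimes\mcH$. The formula follows.
\end{proof}

\subsection{The skeletal filtration}

For a closed $d$-manifold $M$, let $F^s\subseteq KO(M)$ consist of the classes that vanish on the $(s-1)$-skeleton. Thus $F^1$ consists of the classes of rank zero, $F^2$ consists of those that also have $w_1=0$, and $F^{d+1}=0$. The filtration is preserved by pullback and satisfies $F^sF^{s'}\subseteq F^{s+s'}$. By the Atiyah--Hirzebruch spectral sequence \cite{AH61}, $F^s/F^{s+1}$ is a subquotient of $H^s(M;\pi_s(BO))$ for $s\ge1$. By Bott periodicity it vanishes unless $s\equiv0,1,2,4\pmod 8$. List the positive integers in these residue classes as
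\[
m_0,m_1,m_2,\ldots=1,2,4,8,9,10,12,16,\ldots.
\]
Then
\begin{equation}\label{eqn:jump}
F^{m_j}\cdot F^1\subseteq F^{m_{j+1}},\qquad
m_j\ge2j,\qquad m_j>2j\ \text{ if }j\equiv3\ (\mathrm{mod}\ 4).
\end{equation}

We need one differential. If $d\equiv2\pmod 8$, then $\pi_{d-1}(BO)=\pi_d(BO)=\Z/2$, and the second differential between these two rows is $\mathrm{Sq}^2$ \cite{Fuj67}. In this case
\begin{equation}\label{eqn:top}
F^d=0\quad\text{whenever}\quad \mathrm{Sq}^2:H^{d-2}(M;\Z/2)\to H^d(M;\Z/2)\ \text{ is surjective.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
Stably isomorphic bundles of rank $d+1$ on a $d$-dimensional complex are isomorphic. So it is enough to prove \eqref{eqn:splitting} in $KO$.

For an algebraic line bundle $\mcL$ on $X$, to be chosen below, put
\[
\epsilon_0=\tau_X+1-k-(d+1-k)\mcL\in F^1 .
\]
Starting from $X_0=X$, apply Lemma~\ref{lem:determinantal} to $(X_{j-1},\epsilon_{j-1})$ to obtain $X_j$ and $\mcH_j$, and put $\epsilon_j=\epsilon_{j-1}(1-\mcH_j)$. By induction,
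\[
\tau_{X_j}+1=(k-j)+\mcH_1+\cdots+\mcH_j+(d+1-k)\mcL+\epsilon_j .
\]
It therefore suffices to arrange that $\epsilon_k=0$. By \eqref{eqn:jump}, we always have $\epsilon_k\in F^{m_k}$.

\emph{Case 1: $d$ is odd, or $d\equiv6\pmod8$.} Here $m_k>d$, so $\epsilon_k=0$ for any $\mcL$.

\emph{Case 2: $d\equiv0\pmod4$.} Take $\mcL=\det TX$. Since $d+1-k=k+1$ is odd, $w_1(\epsilon_0)=0$. So $\epsilon_0\in F^{m_1}$ and $\epsilon_k\in F^{m_{k+1}}$, which vanishes because $m_{k+1}\ge d+2$.

\emph{Case 3: $d\equiv2\pmod8$ and $d\ge10$.} Choose a point on each component of $X(\R)$. Before starting the construction, blow up a smooth complete intersection of codimension four through these points. Each real component now contains an exceptional fiber $\R\Pj^3$. This fiber is parallelizable, and its normal bundle is the sum of the tautological line bundle and a trivial bundle. Hence the Wu class $v_2=w_2+w_1^2$ of the component restricts nontrivially to it. By Poincar\'e duality, $\mathrm{Sq}^2$ surjects onto the top cohomology. By Lemma~\ref{lem:degree}, this remains true after further modifications. Since $m_k=d$, we get $\epsilon_k=0$ from \eqref{eqn:top}.

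\emph{Case 4: $d=2$.} Here we argue directly. Blow up one point on each real component of odd Euler characteristic, so that $w_2(X'(\R))=0$. Bundles of rank three on a surface are classified by $w_1$ and $w_2$. So \eqref{eqn:splitting} holds with $\mcH_1=\det TX'$ and $\mcL$ trivial.
\end{proof}

\section{Cross-Sections to a Periodic Flow}\label{sec:flow}

Let $V=\R^{d+1}$, with coordinates $s_i$, standard basis $\mathbf e_i$ and coordinate vector fields $\partial_i$. All distances in $V$ are taken in the sup norm. Consider the vector field
\[
v=\sum_{i=1}^{d+1}\sin(\pi s_i)\,\partial_i .
\]
In each coordinate it flows away from the even integers and towards the odd integers. A map from a $d$-manifold to a $(d+1)$-manifold is \emph{transverse} to a vector field if, at every point, the vector field and the image of the differential span the tangent space of the target.

\begin{prop}\label{prop:section}
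Let a finite group $G$ act on $V$ by signed permutations of the coordinates, and freely on a closed $d$-manifold $\hM$. Put $M=\hM/G$, and suppose that $TM\oplus\R\cong\hM\times_GV$. Then there is a smooth $G$-equivariant map $\hM\to V$ transverse to $v$.
\end{prop}

We will immerse $\hM$ in $V$, magnify it, and replace it by a smoothed staircase. Approximation by staircases in a fine cubical grid is a familiar device; see for example \cite{BHV11}. What matters here is that the staircase can be made to follow the direction of the flow.

\subsection{A flat collar}

Let $W=\hM\times\R$, with $G$ acting on the first factor. Let $t:W\to\R$ be the projection, and let $K=\hM\times[-3,3]$. Given a local diffeomorphism $W\to V$, we use the symbols $s_i$, $\partial_i$ and $v$ for their pullbacks to $W$.

\begin{lem}\label{lem:collar}
There are a $G$-equivariant local diffeomorphism $\sigma:W\to V$ and a $G$-invariant vector field $\nu=\sum\nu_i\partial_i$ on $W$, with $\nu(t)>0$ on $K$, such that each $w\in K$ has an open neighborhood $C_w$ with the following properties.
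\begin{enumerate}
\item[(i)] The map $\sigma$ takes $C_w$ diffeomorphically onto the open cube of radius $4$ about $\sigma(w)$.
\item[(ii)] On $C_w$ we have $|t-t(w)|<1$.
\item[(iii)] If $\nu_i(w)\ne0$, then $\partial_it$ has the same sign as $\nu_i(w)$ throughout $C_w$.
\end{enumerate}
\end{lem}

\begin{proof}
Equivariant maps $\hM\to V$ are the sections of the flat bundle $E=\hM\times_GV$. Such a map is an immersion exactly when the covariant derivative $TM\to E$ is injective. In a flat local trivialization, this is the immersion relation for maps $\R^d\to\R^{d+1}$, which is open and ample. Gromov's convex integration theorem states that an open ample first-order relation with a formal solution has a genuine solution \cite[Theorem 18.4.1]{EM02}. The hypothesis provides a formal solution, so there is an equivariant immersion $f:\hM\to V$.

The normal line bundle $E/TM$ has $w_1=0$, so $f$ has an equivariant unit normal field $\mathbf n$. For small $\delta>0$, the map
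\[
\sigma(y,t)=f(y)+\delta\arctan(t)\,\mathbf n(y)
\]
is an equivariant local diffeomorphism.

Choose $c>0$ with $\max_i|\partial_it|>c$ on $K$. Let $\theta$ be a smooth odd function that vanishes on $[-c,c]$ and is positive on $(c,\infty)$. The field $\nu=\sum\theta(\partial_it)\partial_i$ is $G$-invariant and satisfies $\nu(t)>0$ on $K$. By compactness, there is $r>0$ such that each $w\in K$ has a neighborhood $C_w$, mapped diffeomorphically onto the cube of radius $r$ about $\sigma(w)$, on which $|t-t(w)|<1$ and $|\partial_it-\partial_it(w)|<c$ for all $i$. This gives (ii) and (iii). Now multiply $\sigma$ by $4/r$, keeping the field $\nu$. This gives (i) and changes none of the signs in (iii).
\end{proof}

Two local inverses of $\sigma$ that agree at a point agree on the intersection of their cubes, since this intersection is connected. We may therefore make local constructions in any of the charts $C_w$, identifying it with its image in $V$.

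\subsection{The staircase function}

\begin{lem}\label{lem:staircase}
There is a smooth $G$-invariant function $h:\hM\times(-2,2)\to[0,1]$ such that
\begin{enumerate}
\item[(a)] $h=0$ where $t\le-1$, and $h=1$ where $t\ge1$;
\item[(b)] $v(h)>0$ wherever $0<h<1$;
\item[(c)] $\nu(h)\ge0$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Call $p\in W$ a \emph{lattice point} if $\sigma(p)\in\Z^{d+1}$. For a lattice point $p\in K$, let $R(p)$ be the set of $q\in C_p$ such that $\sigma(q)\in(2\Z)^{d+1}$ and $|\sigma(q)-\sigma(p)|\le1$. In coordinates, $q_i=p_i$ if $p_i$ is even, and $q_i=p_i\pm1$ if $p_i$ is odd. Put
\[
\chi(p)=\begin{cases}1&\text{if $t(q)>0$ for some $q\in R(p)$,}\\0&\text{otherwise.}\end{cases}
\]
Choose a smooth even function $\phi:\R\to[0,1]$, vanishing outside $(-1,1)$, with $\phi'<0$ on $(0,1)$ and $\phi(y)+\phi(y-1)=1$ for $y\in[0,1]$. Define
\[
h(w)=\sum_{p}\chi(p)\prod_{i=1}^{d+1}\phi\bigl(s_i(w)-s_i(p)\bigr),
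\]
where $p$ runs over the lattice points of $C_w$. These lie in $K$ by (ii). Only those within distance $1$ of $w$ contribute, so $h$ is smooth. It is $G$-invariant because $\chi$ is invariant and $\phi$ is even. Property (a) follows from (ii).

Fix $w$, and let $Q\subseteq C_w$ be a closed unit lattice cube containing it. The $i$-th side of $Q$ has one even endpoint and one odd endpoint $o_i$. Put $u_i=\phi(s_i-o_i)$. On $Q$, the function $h$ is the multilinear function of $(u_1,\ldots,u_{d+1})\in[0,1]^{d+1}$ that agrees with $\chi$ at the vertices.

(b) Let $p,p'$ be the ends of an edge of $Q$ in direction $i$, with $p_i$ even and $p'_i$ odd. Then $R(p)\subseteq R(p')$, so $\chi(p')-\chi(p)\ge0$. The derivative $\partial h/\partial u_i$ is a weighted average of these differences, and so is nonnegative. Also $v(u_i)\ge0$, with strict inequality when $0<u_i<1$. Hence every term of
\[
v(h)=\sum_i\frac{\partial h}{\partial u_i}\,v(u_i)
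\]
is nonnegative. Suppose that $0<h(w)<1$, and let $Q'$ be the face of $Q$ containing $w$ in its relative interior. Since $h(w)$ is an average of the values of $\chi$ at the vertices of $Q'$, these values are not all equal. So $\chi$ jumps along some edge of $Q'$, say in direction $i$. This edge has positive weight in $\partial h/\partial u_i$ at $w$, and $0<u_i(w)<1$. The $i$-th term is therefore positive.

(c) Suppose that $\nu_i(w)>0$. By (iii), $t$ increases with $s_i$ on $C_w$. Let $p$ and $p+\mathbf e_i$ be vertices of $Q$, and let $q\in R(p)$. Either $q$ or $q+2\mathbf e_i$ belongs to $R(p+\mathbf e_i)$, and both sets $R(p)$, $R(p+\mathbf e_i)$ lie in $C_w$. Hence $\chi(p+\mathbf e_i)\ge\chi(p)$, and it follows that $\partial_ih(w)\ge0$. In the same way, $\nu_i(w)<0$ implies $\partial_ih(w)\le0$. So every term of $\nu(h)=\sum\nu_i\partial_ih$ is nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:section}]
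We work on the compact band $\hM\times[-1,1]$. By (b), $v(h)$ has a positive lower bound $\kappa$ on the set where $\frac14\le h\le\frac34$. Choose $0<\eta<\frac14$ with $\eta|v(t)|<\kappa$ on the band, and let
\[
\Sigma=\{w\in\hM\times[-1,1]:h(w)+\eta\, t(w)=\tfrac12\}.
\]
On $\Sigma$ we have $\frac14\le h\le\frac34$, and hence $v(h+\eta t)>0$. By (a), $\Sigma$ misses the boundary of the band. So $\Sigma$ is a closed $G$-invariant hypersurface transverse to $v$.

Since $\nu(t)>0$, each trajectory of $\nu$ in the band runs from $t=-1$ to $t=1$ and crosses $\hM\times\{0\}$ once. Along it, $h+\eta t$ increases from $-\eta$ to $1+\eta$, with positive derivative by (c). So it also crosses $\Sigma$ once, transversally. Following the trajectories gives an equivariant diffeomorphism $\hM\to\Sigma$. Its composite with $\sigma$ is the required map.
\end{proof}

\section{Stable Reduction and Uniformization}\label{sec:reduction}

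Let $\xi=\sum x_i\,\partial/\partial x_i$ be the vector field of the diagonal scaling action of $\mathbb G_m$ on $(\Pj^1)^{d+1}$. The covering map
\begin{equation}\label{eqn:tan}
V\longrightarrow(\R\Pj^1)^{d+1},\qquad x_i=\tan(\pi s_i/2),
\end{equation}
carries $v$ to $\pi\xi$. This is how Section~\ref{sec:flow} relates to moduli of curves.

\subsection{Resolving a cross-section}

We keep the notation $Y=\Mb{\mcB}$ of Section~\ref{subsec:hassett}.

\begin{lem}\label{lem:reduction}
Let $\hU$ be a smooth quasi-projective real scheme of pure dimension $d$, and let $x:\hU\to(\Pj^1)^{d+1}$ be a morphism transverse to $\xi$ at every complex point. Then the open set $\hU^\circ$ on which the $x_i$ are distinct points of $\mathbb G_m$ is dense. The closure $\hZ\subseteq\hU\times Y$ of the graph of the induced map $\hU^\circ\to Y^\circ$ is smooth, and the projection $\hZ\to Y$ is \'etale.
\end{lem}

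\begin{proof}
By transversality, $\xi$ does not vanish on the image of $x$. So the open sets $\hU_c=\{x_c\ne0,\infty\}$ cover $\hU$. The functions $x_c$ and $(x_i/x_c)_{i\ne c}$ identify the corresponding open set of $(\Pj^1)^{d+1}$ with $\mathbb G_m\times(\Pj^1)^d$, and $\xi$ spans the tangent line of the first factor. Transversality therefore says that
\[
z_c=(x_i/x_c)_{i\ne c}:\hU_c\longrightarrow(\Pj^1)^d
\]
is \'etale. Since $\hU^\circ=z_c^{-1}(\rho_c(Y^\circ))$, this set is dense in every $\hU_c$.

Form the fiber product of $z_c$ with the morphism $\rho_c$ of \eqref{eqn:rho}. It is a closed subscheme of $\hU_c\times Y$ that is \'etale over $Y$. In particular it is smooth, and the preimage of $Y^\circ$ is dense in it. This preimage is the graph of $\hU^\circ\to Y^\circ$. So the fiber product equals $\hZ\cap(\hU_c\times Y)$, and the lemma follows.
\end{proof}

\begin{exmp}
The real sphere $\sum x_i^2=1$ is transverse to $\xi$. It doubly covers $\R\Pj^d$, the real Hassett space at the bottom of the tower \eqref{eqn:tower} for $n=d+2$. For $b=1$, Lemma~\ref{lem:reduction} pulls back Kapranov's blowups to the sphere. The result is the double cover of $\Mb{d+3}(\R)$ used in \cite{LL25}.
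\end{exmp}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:etale}]
We begin with part (1). By Proposition~\ref{prop:tangent}, we may assume that \eqref{eqn:splitting} holds on $M=X(\R)$.

\emph{Step 1: the torsor.} Let $G=(\Z/2)^{k+1}$, with basis $g_0,\ldots,g_k$ and dual sign characters $\alpha_0,\ldots,\alpha_k$. Let $g_0$ act on $V$ by $-1$, and for $j\ge1$ let $g_j$ exchange the coordinates $2j-1$ and $2j$. This is possible because $2k\le d+1$. We identify $G/\langle g_0\rangle$ with $T$. As a representation,
\begin{equation}\label{eqn:rep}
V\cong\alpha_0\alpha_1\oplus\cdots\oplus\alpha_0\alpha_k\oplus\alpha_0^{\oplus(d+1-k)} .
\end{equation}

Embed $X$ in a projective space and remove the quadric $\sum y_i^2=0$. This leaves an affine open set $U$ containing $M$. Put $\mcL_0=\mcL$ and $\mcL_j=\mcL\otimes\mcH_j$. The sum of the squares of a finite generating set of $\mcL_j^\vee|_U$ is an algebraic quadratic form on $\mcL_j|_U$, positive definite at real points. After passing to a smaller affine open set containing $M$, these forms are nondegenerate everywhere. The unit vectors in each $\mcL_j$ then form an \'etale double cover of $U$. The fiber product of these covers is a $G$-torsor $\hU\to U$, whose fibers over real points consist of real points.

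Thus $\hM=\hU(\R)$ is a principal $G$-bundle over $M$, and the line bundle associated to $\alpha_j$ is $\mcL_j$. Comparing \eqref{eqn:rep} with \eqref{eqn:splitting} gives $\hM\times_GV\cong TM\oplus\R$.

\emph{Step 2: an algebraic cross-section.} By Proposition~\ref{prop:section}, there is an equivariant map $(s_1,\ldots,s_{d+1}):\hM\to V$ transverse to $v$. Put
\[
p_i=\sin(\pi s_i/2),\qquad q_i=\cos(\pi s_i/2),\qquad x_i=[p_i:q_i].
\]
By \eqref{eqn:tan}, the map $x:\hM\to(\R\Pj^1)^{d+1}$ is transverse to $\xi$. Since $\hM$ is compact, $x$ remains well defined and transverse after a $C^1$-small change of $(p,q)$.

The map $(p,q):\hM\to\R^{2d+2}$ is equivariant for a linear action of $G$: the element $g_0$ sends $(p,q)$ to $(-p,q)$, and the other $g_j$ permute the indices. As $\hU$ is affine, the Weierstrass theorem lets us approximate $(p,q)$ in the $C^1$ topology by regular functions on $\hU$. Averaging over $G$ makes the approximation equivariant. So we may assume that the $p_i$ and $q_i$ are regular.

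The points of $\hU$ at which some pair $(p_i,q_i)$ vanishes, or at which $x$ is not transverse to $\xi$, form a closed $G$-invariant set without real points. Its image in $U$ is closed. That image has no real points either, because all preimages of real points are real. We remove it from $U$. Now $x:\hU\to(\Pj^1)^{d+1}$ satisfies the hypothesis of Lemma~\ref{lem:reduction}.

\emph{Step 3: descent.} Let $\hZ\subseteq\hU\times Y$ be given by Lemma~\ref{lem:reduction}, and let $G$ act on $Y$ through $T$. The element $g_0$ multiplies all the $x_i$ by $-1$, which does not change the point of $Y^\circ$. Hence $\hU^\circ\to Y^\circ$ is $G$-equivariant, and $\hZ$ is $G$-invariant. The action on $\hZ$ is free because it is free on $\hU$. Put
\[
Z=\hZ/G,\qquad Z_1=\hZ/\langle g_0\rangle .
\]
Both are smooth and quasi-projective, $Z_1\to Z$ is a $T$-torsor, and $\hZ\to Y$ descends to a $T$-equivariant \'etale morphism $Z_1\to Y$. The natural map $\hZ\to Z\times_U\hU$ is a map of $G$-torsors over $Z$, and so is an isomorphism. Therefore the fibers of $\hZ\to Z$ and of $Z_1\to Z$ over real points consist of real points.

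The morphism $\hZ\to\hU$ is proper and is an isomorphism between dense $G$-invariant open sets. So $Z\to U$ is projective and birational. Embed $Z$ as a closed subscheme of some $U\times\Pj^m$, take its closure in $X\times\Pj^m$, and resolve the singularities without changing the smooth locus \cite{Hir64}. This gives a modification $X'\to X$ in which the preimage of $U$ is $Z$. Since $U$ contains $X(\R)$, the set $Z$ contains $X'(\R)$. This proves (1).

For (2), we have $TM\oplus\R\cong\R^{d+1}$. So Steps 2 and 3 apply with $G$ trivial and $\hU=U$. We take the closure of $Z$ in $X\times Y$ before resolving, and the projection to $Y$ is then defined on all of $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:etale}(1) with $b=1$. Then $Z_1(\R)$ is a principal $T$-bundle over the closed manifold $X'(\R)$, and $Z_1(\R)\to\Mb{d+3}(\R)$ is a $T$-equivariant local diffeomorphism. Since $T\subseteq S_{d+2}$, Lemma~\ref{lem:cover} shows that $X'(\R)$ is uniformized by $J_{d+2}$. The universal cover of $\Mb{d+3}(\R)$ is contractible by \cite{DJS98}.
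\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:steenrod}]
By Thom's theorem \cite{Tho54}, the class is the image of the fundamental class of a closed smooth manifold. Realize each component as the real locus of a smooth projective variety, and apply Theorem~\ref{thm:main} and Lemma~\ref{lem:degree}.
\end{proof}

\section{Weighted and pure cactus groups}\label{sec:sharp}

We end by proving Theorem~\ref{thm:sharp}. By Lemma~\ref{lem:degree}, it is enough in each case to show that no connected manifold $N$ uniformized by the group in question maps to $X(\R)$ with degree $1$ mod $2$. Put $n=d+2$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
Let $B_j\subseteq\Mb{\mcA(a)}(\R)$ be the locus of curves with exactly $j$ nodes. It is an $S_n$-invariant submanifold of codimension $j$. We claim that its components have finite fundamental groups, and that it is empty for $j>d-2$.

The curves with a given tree of components form a product of configuration spaces, one for each vertex of the tree. On each irreducible component, place at $\infty$ the last marking or the node leading to it. The remaining $\ell$ markings and nodes, taken up to affine transformations, range over an open subset of $\R\Pj^{\ell-2}$. The nodes must differ from all the other points, which removes hyperplanes. No $a+1$ markings may coincide, which removes linear subspaces of codimension $a\ge3$ and so does not affect fundamental groups. If there is a node among the $\ell$ points, the complement of the hyperplanes is a union of convex cells, so the components of this factor are simply connected. If there is none, stability gives $\ell\ge a+1\ge4$. The factor then has dimension at least two and fundamental group $\Z/2$. Every tree has a vertex of the second kind, and the claim follows.

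Now let $N$ be uniformized by $J_n^a$. The $B_j$ induce a partition of $N$ into submanifolds $N_0,\ldots,N_{d-2}$. Each component of $N_j$ has a finite cover in common with a component of $B_j$, and so has finite fundamental group. Tubular neighborhoods of the $N_j$ thus cover $N$ by $d-1$ open sets, on each of which all classes in $H^1(N;\Z)$ vanish. Hence any product of $d-1$ such classes is zero. But a map $N\to(\R\Pj^1)^d$ of degree $1$ mod $2$ would give $d$ such classes with nonzero product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
Kapranov's construction \cite{Kap93} blows up, in order of increasing dimension, the linear subspaces of $\Pj^d$ on which the markings in a set $I\subseteq\{1,\ldots,n\}$ coincide, for $3\le|I|\le n-1$. Such a subspace has codimension $|I|-1$. Writing $\psi$ for the pullback of the hyperplane class, the canonical class of $\Mb{n+1}$ is therefore
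\[
-(d+1)\psi+\sum_{3\le|I|\le n-1}(|I|-2)D_I,\qquad D_I\cong\Mb{|I|+1}\times\Mb{n-|I|+2}.
\]
Since $d+1=n-1$ is even, $w_1(\Mb{n+1}(\R))$ is Poincar\'e dual to the sum of the $D_I(\R)$ with $|I|$ odd and $3\le|I|\le n-2$. Each of these is a product $P_1\times P_2$ of two aspherical manifolds of dimensions between $1$ and $d-2$.

Let $M=X(\R)$, let $N$ be a connected finite cover of $\Mb{n+1}(\R)$, and suppose that $f:N\to M$ has degree $1$ mod $2$. As $M$ is nonorientable, there is $y\in H^{d-1}(M;\Z/2)$ with $\mathrm{Sq}^1y=w_1(M)\,y\ne0$. Then
\[
w_1(N)\,f^*y=\mathrm{Sq}^1f^*y=f^*\mathrm{Sq}^1y\ne0 .
\]
So $f^*y$ restricts nontrivially to some component $P$ of the preimage of one of the products $P_1\times P_2$.

The group $\Lambda=\pi_1(P)$ has finite index in $\pi_1(P_1)\times\pi_1(P_2)$. The subgroups $\Lambda_i=\Lambda\cap\pi_1(P_i)$ commute, and their product has finite index in $\Lambda$. If $f_*(\Lambda_1)$ is trivial, then $f_*:\Lambda\to\pi_1(M)$ factors through a subgroup of $\pi_1(P_2)$, and likewise with the indices exchanged. Suppose instead that both images are nontrivial. The group $\pi_1(M)$ is torsion-free, and its nontrivial elements have cyclic centralizers. So each $f_*(\Lambda_i)$ is abelian, and $f_*(\Lambda_1\Lambda_2)$ is abelian and hence cyclic. Then $f_*(\Lambda)$ is torsion-free and virtually cyclic, so it is $\Z$.

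In every case, $f_*|_\Lambda$ factors through a group with a classifying space of dimension at most $d-2$. Since $M$ is aspherical, $f|_P$ factors through that space up to homotopy. So $f^*y$ vanishes on $P$, a contradiction.

Finally, closed nonorientable hyperbolic manifolds exist in every dimension $d\ge3$ \cite{LR01}, and each is the real locus of a smooth projective variety.
\end{proof}

\begin{rmk}[Remaining questions]
We do not know whether the pure cactus group suffices for all varieties of a given even dimension $d\ge4$. Our construction also gives no bound on the index of the subgroups in Theorem~\ref{thm:main}, and it does not show that $X'\to X$ can be chosen to be a composite of blowups with smooth centers.
\end{rmk}

\end{document}
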